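\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}

\title[Local dynamical degrees of finite germs]
{Every large real number is a local dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:(\C^d,0)\to(\C^d,0)$ be a finite holomorphic germ. Its $k$-th local dynamical degree $\lambda_k(f)$ is the growth rate of the intersection multiplicities $V\cdot f^n_*W$, where $V$ and $W$ are very general linear subspaces with $\operatorname{codim}V=\dim W=k$. For $d\leq2$, these rates are known to be algebraic integers of degree at most two. We prove that, for $2\leq k\leq d-1$, every sufficiently large real number is of the form $\lambda_k(f)$. In particular, local dynamical degrees form an uncountable set already in dimension three. We also show that $\lambda_2$ can be transcendental at a fixed point of an endomorphism of $\mathbf{P}^3$ defined over $\mathbb{Q}$.
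\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All germs in this paper are complex analytic.

\medskip

Let $f:(\C^d,0)\to(\C^d,0)$ be a finite germ, and let $V$ and $W$ be germs of submanifolds of complementary dimensions. Arnold asked how fast the intersection multiplicities $V\cdot f^n_*W$ at the origin can grow \cite[Problems~1994-49 and~1994-50]{Arn04}. Gignac showed that they can grow arbitrarily fast for special $V$ and $W$, but at most exponentially for very general ones \cite[Theorems~A and~B]{Gig14}. For general linear subspaces with $\operatorname{codim}V=\dim W=k$, the number
$$ e_k(f):=V\cdot f_*W $$
is a mixed multiplicity of the maximal ideal and its pullback. It is therefore a conjugacy invariant, and so is the \emph{$k$-th local dynamical degree}
$$ \lambda_k(f):=\lim_{n\to\infty}e_k(f^n)^{1/n}. $$
Thus $\lambda_1(f)$ is the asymptotic attraction rate, and $\lambda_d(f)$ is the local topological degree.

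These invariants are well understood for superattracting germs of $(\C^2,0)$. Favre and Jonsson proved that $\lambda_1(f)$ is an algebraic integer of degree at most two \cite[Theorem~A]{FJ07}. Gignac and Ruggiero proved that $e_1(f^n)$ eventually satisfies an integral linear recurrence \cite[Theorem~A]{GR14}, and Gignac obtained the same conclusion for the generic intersection multiplicities in Arnold's problem \cite[Theorem~C]{Gig14}. The theorem of Favre and Jonsson was later extended to normal surface singularities \cite[Theorem~E]{GR21} and, recently, to all two-dimensional regular local rings \cite[Theorem~1.1]{Shi26}. In higher dimensions, Gignac's exponential bound leaves the nature of the growth open.

\begin{question}\label{ques: main}
Let $d\geq3$. Which real numbers are local dynamical degrees of finite germs of $(\C^d,0)$? Are they algebraic integers, and do the sequences $e_k(f^n)$ eventually satisfy linear recurrences?
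\end{question}

For $k=1$, the algebraicity question is raised, for arbitrary Noetherian local rings, in \cite[Question~6]{MMS13}. We do not treat that case. Our subject is the intermediate range $2\leq k\leq d-1$, which first appears in dimension three.

We begin by showing that both properties fail for polynomial germs.

\begin{theorem}\label{thm: polynomial}
The following polynomial maps extend to endomorphisms of $\mathbf{P}^3$, and their germs at the origin have the stated properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item Let
$$ f=\bigl(x^{81}+x^2(y-2x),\ y^{81}+(y-x)(y-2x),\ z^{81}+z^{27}\bigr). $$
Then $\lambda_2(f)=81/\sqrt[3]{4}$, which is not an algebraic integer. For no $s\geq1$ does the sequence $(e_2(f^{sn}))_n$ eventually satisfy a linear recurrence with constant coefficients.
\item For $p=1,2,3$, let
$$ f_p=\bigl(x^{25}+x^{5-p}(y^p-2x^p),\ y^{25}+(y-x)(y^p-2x^p),\ z^{25}+z^{17}\bigr). $$
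Then at least one of $\lambda_2(f_1)$, $\lambda_2(f_2)$, $\lambda_2(f_3)$ is transcendental.
\end{enumerate}
\end{theorem}

In the global setting, the first transcendental dynamical degree was found by Bell, Diller, and Jonsson \cite{BDJ20}. A polynomial map of $\mathbf{A}^3$ with transcendental second dynamical degree appeared recently in \cite{Pol26}; that map is homogeneous and is not finite at the origin. On the other hand, Bonifant and Forn{\ae}ss proved that rational self-maps of projective space have only countably many degree sequences \cite{BF00}. Our main theorem shows that in the local setting even countability fails, and that size is the only obstruction once a fixed threshold is passed.

\begin{theorem}\label{thm: main}
There is a constant $\lambda_*$ such that, for every real number $\lambda\geq\lambda_*$, there exists a finite holomorphic germ $f:(\C^3,0)\to(\C^3,0)$ with $df_0=0$ and $\lambda_2(f)=\lambda$.
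\end{theorem}

By the results recalled above, the dimension in Theorems~\ref{thm: polynomial} and~\ref{thm: main} is the smallest possible. Some lower bound on $\lambda$ is necessary, because no local dynamical degree in dimension $d$ lies in the interval $(1,2^{1/d})$. Nonpolynomial germs are necessary as well; see Remark~\ref{rem: restrictions} for both facts. We do not compute a value of $\lambda_*$.

The theorem extends to all intermediate degrees, with the same constant.

\begin{theorem}\label{thm: all dimensions}
Let $d\geq3$ and $2\leq k\leq d-1$. For every real number $\lambda\geq\lambda_*$, there exists a finite holomorphic germ $f:(\C^d,0)\to(\C^d,0)$ with $\lambda_k(f)=\lambda$.
\end{theorem}

\medskip

\noindent\textbf{Sketch of the proof of Theorem~\ref{thm: main}.} We view a general line as a point over a valued field. Then $e_2(f^n)$ is the sum of the valuations of its $n$-th preimages (Lemma~\ref{lem: fibre formula}). We start from a plane germ $g$ whose inverse branches are labelled by six letters. One letter divides valuations by $7$, and the other five divide them by $1400$. Every infinite sequence of letters determines a holomorphic curve, as in the Cantor bouquets of Yamagishi \cite{Yam01} and Gignac \cite{Gig14}. We insert the equation of finitely many of these curves into the third component of $f$. The growth of $e_2(f^n)$ is then governed by positive operators acting on concave functions of one real variable (Proposition~\ref{prop: transfer}). Changing the $k$-th letter of one curve strictly increases the relevant spectral radius. The key estimate is that this increase is no larger than the one obtained by changing the $(k+1)$-st letters of all the curves (Proposition~\ref{prop: comparison}). The letters can therefore be used as digits, and a greedy choice realizes every number in a nondegenerate interval. Iterating the germs gives a half-line.

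\section{Preliminaries}

We write $R:=\C[[x_1,\ldots,x_d]]$ and denote its maximal ideal by $\fm$. A germ $f:(\C^d,0)\to(\C^d,0)$ is \emph{finite} if the ideal $f^*\fm$ generated by its components is $\fm$-primary. In that case $f^*:R\to R$ is finite free of rank $\deg f:=\dim_\C R/f^*\fm$.

\subsection{Mixed multiplicities}

Let $\mathfrak{a}_1,\ldots,\mathfrak{a}_d$ be $\fm$-primary ideals, and fix any finite set of generators for each of them. By a theorem of Teissier \cite{Tei73} (see \cite[Section~4]{Gig14}), their mixed multiplicity equals $\dim_\C R/(h_1,\ldots,h_d)$, where $h_i$ is a general linear combination of the chosen generators of $\mathfrak{a}_i$.

\begin{definition}
For a finite germ $f$ and $1\leq k\leq d$, let $e_k(f)$ be the mixed multiplicity of $k$ copies of $f^*\fm$ and $d-k$ copies of $\fm$. Thus
$$ e_k(f)=\dim_\C R/(l_1\circ f,\ldots,l_k\circ f,l_{k+1},\ldots,l_d) $$
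for general linear forms $l_1,\ldots,l_d$.
\end{definition}

By the projection formula, this agrees with the definition in the Introduction. An intersection multiplicity is at least the product of the multiplicities of the two cycles (cf. \cite[Section~12.4]{Ful98}). Hence, for finite germs $f$ and $f'$ and general $V$ and $W$,
$$ e_k(f\circ f')=f^*V\cdot f'_*W\geq\operatorname{mult}_0(f^*V)\operatorname{mult}_0(f'_*W)=e_k(f)e_k(f'). $$
It follows that the limit $\lambda_k(f)$ exists and equals $\sup_n e_k(f^n)^{1/n}$, and that $\lambda_k(f^s)=\lambda_k(f)^s$. It is finite by \cite[Theorem~B]{Gig14}.

\begin{remark}\label{rem: restrictions}
One has $e_k(f)=1$ if and only if $df_0$ has rank at least $k$. The rank of $(df_0)^n$ is constant for $n\geq d$. Hence either $\lambda_k(f)=1$, or $e_k(f^d)\geq2$ and $\lambda_k(f)\geq2^{1/d}$.

The numbers $e_k(f^n)$ do not change when a field automorphism of $\C$ is applied to the coefficients of a polynomial germ. Finite tuples of complex numbers fall into countably many orbits under such automorphisms. Thus polynomial germs have only countably many local dynamical degrees.
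\end{remark}

\subsection{Fibres over a valued field}

Let $K$ be the completion of the field of Puiseux series in $t$ over $\C$. It is algebraically closed. Let $v$ be its valuation, normalized by $v(t)=1$, and let $\mathcal{O}_K$ and $\fm_K$ be the valuation ring and its maximal ideal. We write $\mathbb{D}^d$ for the set of $d$-tuples of elements of $\fm_K$. For $P\in\mathbb{D}^d$, let $v(P)$ be the least valuation of a coordinate of $P$. Every $h\in R$ can be evaluated on $\mathbb{D}^d$, and
\begin{equation}\label{eq: Lipschitz}
v\bigl(h(P)-h(P')\bigr)\geq v(P-P').
\end{equation}

Let $f$ be finite and $P\in\mathbb{D}^d$. The base change of $f^*:R\to R$ along evaluation at $P$ is a $K$-algebra of dimension $\deg f$. By integrality, each of its $K$-points gives a local homomorphism $R\to\mathcal{O}_K$. Such a homomorphism is evaluation at a point $Q\in\mathbb{D}^d$, and $f(Q)=P$. We denote by $f^{-1}(P)$ the multiset of these points, counted with the lengths of the local factors of the algebra. It has $\deg f$ elements. By flatness, the multiplicities multiply under composition.

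\begin{lemma}\label{lem: fibre formula}
For a general $\xi\in\C^d$, we have
$$ e_{d-1}(f)=\sum_{Q\in f^{-1}(t\xi)}v(Q). $$
\end{lemma}

\begin{proof}
Let $l_1,\ldots,l_{d-1}$ be linear equations of the line $\C\xi$. The ring $B:=R/(l_1\circ f,\ldots,l_{d-1}\circ f)$ is the base change of $f^*$ along the parametrization $t\mapsto t\xi$. It is therefore finite free over $\C[[t]]$. For a general linear form $l$,
$$ e_{d-1}(f)=\dim_\C B/lB=v\bigl(\det(l:B\to B)\bigr)=\sum_{Q\in f^{-1}(t\xi)}v(l(Q)). $$
Since the fibre is finite, a general $l$ also satisfies $v(l(Q))=v(Q)$ for all $Q$ in it.
\end{proof}

\section{Proof of Theorem~\ref{thm: polynomial}}

\subsection{A family of plane germs}\label{subsec: plane germs}

Fix positive integers $p,a,b$ with $a<b$, and put $\Sigma:=\{0,1,\ldots,p\}$. Let $r_0:=x$, and let $r_1,\ldots,r_p\in x\C[x]$ be distinct polynomials with $r_s'(0)\notin\{0,1\}$. For distinct $s,s'\in\Sigma$, set
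$$ \kappa(s,s'):=\operatorname{ord}_x(r_s-r_{s'}),\qquad \ell_s:=\sum_{s''\neq s}\kappa(s,s''). $$
Put $q_0:=a$ and $q_s:=b$ for $s\geq1$. We assume that
\begin{equation}\label{eq: separation}
q_s-\ell_s>\kappa(s,s')\qquad\text{for all }s\neq s'.
\end{equation}
For $s=0$, this says that $a\geq p+2$. Define $g:=(X,Y)$ by
$$ X:=x^b+x^{a-p}\Pi,\qquad Y:=y^b+(y-x)\Pi,\qquad \Pi:=\prod_{s=1}^p(y-r_s(x)). $$

Fix $s\in\Sigma$ and substitute $y=r_s(x)+x^{q_s-\ell_s}\eta$. By \eqref{eq: separation}, for $s'\neq s$, the quotient $(y-r_{s'})/x^{\kappa(s,s')}$ is a polynomial in $x$ and $\eta$ which is a nonzero constant modulo $x$. Hence $(y-x)\Pi/x^{q_s}$ is a nonzero constant multiple of $\eta$ modulo $x$. If $s=0$, then $x^{a-p}\Pi/x^a$ is a nonzero constant modulo $x$. If $s\geq1$, then $x^{a-p}\Pi$ is divisible by $x^{b+1}$. We may therefore choose a nonconstant affine function $A_s\in\C[\eta]$ such that, in the \emph{$s$-th chart}
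$$ y=r_s(x)+x^{q_s-\ell_s}A_s(\eta), $$
we have
\begin{equation}\label{eq: chart}
X\in x^{q_s}\bigl(\alpha_s+x\C[x,\eta]\bigr),\qquad Y\in x^{q_s}\bigl(\alpha_s\eta+x\C[x,\eta]\bigr)
\end{equation}
for some $\alpha_s\in\C^*$.

\begin{definition}
Let $(x,y)\in\mathbb{D}^2$ with $x\neq0$. This point is \emph{balanced} if $v(x)=v(y)$. It has \emph{type $s$} if $v(y-r_s(x))\geq(q_s-\ell_s)v(x)$, that is, if its coordinate $\eta$ in the $s$-th chart lies in $\mathcal{O}_K$.
\end{definition}

A point of type $s$ is balanced, and by \eqref{eq: separation} it has no other type.

\begin{lemma}\label{lem: plane fibres}
The germ $g$ is finite. If $P$ is balanced, then $g^{-1}(P)$ consists of exactly $q_s$ points of type $s$ for each $s\in\Sigma$. Every such point $Q$ of type $s$ satisfies $v(Q)=v(P)/q_s$.
\end{lemma}

\begin{proof}
By \eqref{eq: chart} and the implicit function theorem, the $s$-th chart gives a smooth branch of $\{Y=0\}$ on which $X$ has order $q_s$. These $p+1$ branches are distinct by \eqref{eq: separation}. Since $Y$ has order $p+1$, it is the product of their equations and a unit. Thus $g$ is finite of degree $\sum_s q_s$.

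Write $P=(X_0,Y_0)$, and choose $\varepsilon\in K$ with $\varepsilon^{q_s}=X_0$. In the $s$-th chart, put $x=\varepsilon\tilde x$ and divide the equations $X=X_0$ and $Y=Y_0$ by $X_0$. We obtain a polynomial system over $\mathcal{O}_K$ whose reduction modulo $\fm_K$ is
$$ \alpha_s\tilde x^{q_s}=1,\qquad \alpha_s\tilde x^{q_s}\eta=\overline{Y_0/X_0}. $$
The reduced system has $q_s$ simple solutions. By Hensel's lemma, they lift to $q_s$ distinct preimages of type $s$ and valuation $v(P)/q_s$. Comparing with $\deg g$, we see that we have found the whole fibre.
\end{proof}

\subsection{Proof of the two assertions}

In this subsection, we take $\Pi=y^p-2x^p$. Then all $\kappa(s,s')$ equal $1$, and \eqref{eq: separation} reduces to $a\geq p+2$.

\begin{proposition}\label{prop: product}
Let $p+2\leq a<c<b$ be integers, and let $f(x,y,z):=(g(x,y),z^b+z^c)$. Then
\begin{equation}\label{eq: binomial}
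e_2(f^n)=\sum_{j=0}^n\binom{n}{j}p^j\min\{c^n,a^{n-j}b^j\}.
\end{equation}
Define $\theta$ by $a^{1-\theta}b^\theta=c$. If $\frac{p}{p+1}\leq\theta\leq\frac{pb}{a+pb}$, then
$$ \lambda_2(f)=\frac{c\,p^\theta}{\theta^\theta(1-\theta)^{1-\theta}}. $$
\end{proposition}

\begin{proof}
Let $\xi\in\C^3$ be general, and write $t\xi=(P,z)$. There are $\binom nj p^j$ words of length $n$ in $\Sigma$ with $j$ nonzero letters. By Lemma~\ref{lem: plane fibres}, each of them accounts for $a^{n-j}b^j$ points of $g^{-n}(P)$, all of valuation $(a^{n-j}b^j)^{-1}$. The third coordinate has $c^n$ preimages in $\fm_K$, all of valuation $c^{-n}$. Lemma~\ref{lem: fibre formula} gives \eqref{eq: binomial}.

Put $H(u):=-u\log u-(1-u)\log(1-u)$. By Stirling's formula, $\log\lambda_2(f)$ is the maximum over $u\in[0,1]$ of the smaller of
$$ H(u)+u\log p+\log c\qquad\text{and}\qquad H(u)+u\log(pb)+(1-u)\log a. $$
The first function decreases on $[\frac{p}{p+1},1]$, the second increases on $[0,\frac{pb}{a+pb}]$, and they agree at $\theta$. Hence the maximum is attained at $u=\theta$.
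\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: polynomial}]
The map in Proposition~\ref{prop: product} has leading homogeneous part $(x^b,y^b,z^b)$, so it extends to an endomorphism of $\mathbf{P}^3$.

For (1), take $(p,a,b,c)=(1,3,81,27)$. Then $\theta=2/3$, and $\lambda_2(f)=81/\sqrt[3]{4}$. No positive power of this number is an algebraic integer. Suppose that $\sum_n e_2(f^{sn})u^n$ were a rational function of $u$. Its coefficients are nonnegative, so its radius of convergence $\lambda_2(f)^{-s}$ would be a pole by Pringsheim's theorem. By Fatou's lemma \cite{Fat06}, the reciprocals of the poles of a rational power series with integer coefficients are algebraic integers. This contradiction proves (1).

For (2), take $(a,b,c)=(5,25,17)$. Then $5^\theta=17/5$, so $\theta$ is irrational and $3/4<\theta<5/6$. Proposition~\ref{prop: product} applies for $p=1,2,3$, and gives $\lambda_2(f_p)=p^\theta\lambda_2(f_1)$. If all three numbers were algebraic, then $2^\theta$, $3^\theta$, and $5^\theta$ would be algebraic. The six exponentials theorem \cite[Chapter~II]{Lan66} states that, if $u_1,u_2$ and $w_1,w_2,w_3$ are two $\mathbb{Q}$-linearly independent families of complex numbers, then some $e^{u_iw_j}$ is transcendental. The families $1,\theta$ and $\log2,\log3,\log5$ give a contradiction.
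\end{proof}

\section{Prescribed dynamical degrees for \texorpdfstring{$(\C^3,0)$}{(C3,0)}}

Throughout this section, $g$ is the germ of Subsection~\ref{subsec: plane germs} with $p=5$, $a=7$, $b=1400$, and
$$ r_1=2x,\qquad r_2=2x+x^{561},\qquad r_s=3x+sx^{281}\quad(s=3,4,5). $$
Thus $\kappa(1,2)=561$, and $\kappa(s,s')=281$ for distinct $s,s'\in\{3,4,5\}$. All other pairs of distinct letters have $\kappa=1$. Consequently,
$$ (q_0,\ell_0)=(7,5),\qquad (q_s,\ell_s)=(1400,565)\quad(1\leq s\leq5), $$
and \eqref{eq: separation} holds. The purpose of this choice is that the letters $1$ and $3$ have the same $q_s$ and $\ell_s$, while their contact orders with the other letters are distributed differently.

\subsection{Curves with prescribed itineraries}

We index sequences $\omega\in\Sigma^{\mathbb{N}}$ from $0$ and denote the shift by $\sigma$. The next lemma is the version for $g$ of the Cantor bouquets in \cite{Yam01} and \cite[Sections~1--3]{Gig14}. See \cite{DFR25} for a non-Archimedean study of such families of curves.

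\begin{lemma}\label{lem: curves}
There are convergent series $\mu_\omega\in\C\{x\}$, indexed by $\omega\in\Sigma^{\mathbb{N}}$, with $\mu_\omega(0)=r'_{\omega_0}(0)$ and the following property. Put $\varphi_\omega:=y-x\mu_\omega(x)$. For every point $Q$ of type $s$,
$$
v(\varphi_\omega(Q))=
\begin{cases}
\kappa(s,\omega_0)\,v(Q), & \text{if }s\neq\omega_0,\\
v\bigl(\varphi_{\sigma\omega}(g(Q))\bigr)-\ell_s\,v(Q), & \text{if }s=\omega_0.
\end{cases}
$$
\end{lemma}

\begin{proof}
Let $\mu\in\C[[x]]$. In the $s$-th chart, $(Y-X\mu(X))/x^{q_s}$ belongs to $\C[\eta][[x]]$ and equals $\alpha_s(\eta-\mu(0))$ modulo $x$. Hence there is a unique $\eta_\mu\in\C[[x]]$ such that
\begin{equation}\label{eq: factorization}
Y-X\mu(X)=x^{q_s}\bigl(\eta-\eta_\mu(x)\bigr)\cdot(\text{a unit of }\C[\eta][[x]]).
\end{equation}
Define $\Gamma_s\mu\in\C[[x]]$ by $x\,\Gamma_s\mu=r_s+x^{q_s-\ell_s}A_s(\eta_\mu)$. If $\mu\equiv\tilde\mu\pmod{x^i}$, then $\eta_\mu\equiv\eta_{\tilde\mu}\pmod{x^i}$. Since $q_s-\ell_s\geq2$, this gives $\Gamma_s\mu\equiv\Gamma_s\tilde\mu\pmod{x^{i+1}}$. Therefore the $x$-adic limit
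$$ \mu_\omega:=\lim_{n\to\infty}\Gamma_{\omega_0}\cdots\Gamma_{\omega_n}(0) $$
exists and satisfies $\mu_\omega=\Gamma_{\omega_0}\mu_{\sigma\omega}$.

To prove convergence, choose $\varepsilon>0$ such that, in every chart, the inequalities
$$ |X|<\varepsilon,\qquad |Y/X-\eta|<1,\qquad |y/x|\leq4 $$
hold for $|x|<\varepsilon$ and $|\eta|\leq5$. This is possible by \eqref{eq: chart}, since $|r_s'(0)|\leq3$. Suppose that $\mu$ is holomorphic and bounded by $4$ on $\{|x|<\varepsilon\}$. By Rouch\'e's theorem, for each such $x$ the equation $Y/X=\mu(X)$ has exactly one root with $|\eta|<5$. This root is simple, so it is holomorphic in $x$, and its Taylor series is $\eta_\mu$. Thus $\Gamma_s\mu$ is again holomorphic and bounded by $4$ on $\{|x|<\varepsilon\}$. By Cauchy's estimates, $\mu_\omega$ converges.

We have $x\mu_\omega\equiv r_{\omega_0}\pmod{x^{q_{\omega_0}-\ell_{\omega_0}}}$. Together with \eqref{eq: separation}, this gives the formula for $s\neq\omega_0$. If $s=\omega_0$, take $\mu=\mu_{\sigma\omega}$. In the $s$-th chart, $\varphi_\omega$ is a nonzero constant multiple of $x^{q_s-\ell_s}(\eta-\eta_\mu)$. Thus \eqref{eq: factorization} says that $\varphi_{\sigma\omega}\circ g$ is the product of $x^{\ell_s}\varphi_\omega$ and a unit. Evaluating at $Q$ finishes the proof.
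\end{proof}

For a finite word $w$ in $\Sigma$, define positive integers $m_\omega(w)$ by the corresponding recursion:
\begin{equation}\label{eq: recursion}
m_\omega(\varnothing):=1,\qquad
m_\omega(sw):=
\begin{cases}
\kappa(s,\omega_0), & \text{if }s\neq\omega_0,\\
q_s\,m_{\sigma\omega}(w)-\ell_s, & \text{if }s=\omega_0.
\end{cases}
\end{equation}

\subsection{The germs and their mixed multiplicities}

Let $\Omega\subset\Sigma^{\mathbb{N}}$ be a nonempty finite set. Put
$$ \varphi:=\prod_{\omega\in\Omega}\varphi_\omega,\qquad m(w):=\sum_{\omega\in\Omega}m_\omega(w). $$
We define $f_\Omega:=F_3\circ F_2\circ F_1$, where
$$
\begin{aligned}
F_1(x,y,z)&:=(x-z^7,\ y-z^7,\ z),\\
F_2(x,y,z)&:=(x,\ y,\ z^{200}+\varphi(x,y)z^{20}),\\
F_3(x,y,z)&:=(g(x,y),\ z).
\end{aligned}
$$
This is a finite holomorphic germ whose differential at the origin is zero.

Let $\cB$ be the Banach space of continuous functions $h:[0,\infty)\to\mathbb{R}$ such that $h(\tau)=\tau h(1)$ for $0\leq\tau\leq1$ and $\|h\|:=\sup_{\tau>0}|h(\tau)|/\tau<\infty$. We order $\cB$ pointwise, and call an operator \emph{positive} if it preserves nonnegative functions. Let $\cC\subset\cB$ be the closed cone of concave nondecreasing functions. It contains
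$$ \iota(\tau):=\tau\qquad\text{and}\qquad h_0(\tau):=\min\{7,\tau\}. $$
For $q,m>0$, define a linear operator $S_{q,m}$ on $\cB$ by
$$ (S_{q,m}h)(\tau):=q\,h\left(\frac{\min\{200\tau,\ 20\tau+7m\}}{q}\right)\qquad(\tau\geq1). $$
It is positive, and its norm is at most $200$. It also preserves $\cC$. Indeed, for $h\in\cC$, the right-hand side defines a concave nondecreasing function $\tilde h$ on $[0,\infty)$ with $\tilde h(0)=0$, and $S_{q,m}h=\min\{\tilde h,\tilde h(1)\iota\}$. For words in $\Sigma$, set
$$ S_\varnothing:=\mathrm{id},\qquad S_{sw}:=S_{q_s,m(sw)}\circ S_w. $$

\begin{proposition}\label{prop: transfer}
Let $a_n:=\sum_{|w|=n}(S_wh_0)(1)$. Then $a_n/7\leq e_2(f_\Omega^n)\leq a_n$ for every $n\geq1$.
\end{proposition}

\begin{proof}
Let $\mathbb{Z}_{(7)}$ be the ring of rational numbers with denominator prime to $7$. Consider $Z=(P,z)\in\mathbb{D}^2\times\mathbb{D}^1$ with $P$ balanced and $z\neq0$. We say that $Z$ is \emph{adapted} to a word $w$ if:
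\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $7v(z)/v(P)$ belongs to $\mathbb{Z}_{(7)}$ and is at least $1$;
\item for every $\omega\in\Sigma^{\mathbb{N}}$,
$$ \min\{v(\varphi_\omega(P)),7v(z)\}=\min\{m_\omega(w)v(P),7v(z)\}. $$
\end{enumerate}
By (a), the function $h_Z(\tau):=\min\{7v(z),\tau v(P)\}$ then belongs to $\cC$, and
\begin{equation}\label{eq: hZ and v}
h_Z(1)/7\leq v(Z)\leq h_Z(1).
\end{equation}

Let $Z$ be adapted to $w$. The points of $f_\Omega^{-1}(Z)$ are the points $Z'=(Q',\zeta)$, where
$$ Q\in g^{-1}(P),\qquad \zeta^{200}+\varphi(Q)\zeta^{20}=z,\qquad Q'=Q+(\zeta^7,\zeta^7), $$
and the roots $\zeta$ are counted with multiplicity. Fix $s\in\Sigma$ and consider those $Z'$ for which $Q$ has type $s$. We claim that they are adapted to $sw$, and that
\begin{equation}\label{eq: one step}
\sum_{Z'}h_{Z'}=S_{q_s,m(sw)}h_Z.
\end{equation}

\smallskip
\noindent\textbf{Step 1.}
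Fix $Q$ of type $s$. Since $v(Q)=v(P)/q_s$ and $7\mid q_s$, condition (a) gives $v(z)/v(Q)\in\mathbb{Z}_{(7)}$. Since $\ell_s/q_s\leq5/7$, it also gives $\ell_sv(Q)\leq5v(z)$. We deduce that, for every $\omega$,
\begin{equation}\label{eq: truncated}
\min\{v(\varphi_\omega(Q)),2v(z)\}=\min\{m_\omega(sw)v(Q),2v(z)\}.
\end{equation}
For $s\neq\omega_0$, this is immediate from Lemma~\ref{lem: curves}. For $s=\omega_0$, apply (b) to $\sigma\omega$, subtract $\ell_sv(Q)$ from both sides, and use Lemma~\ref{lem: curves} and \eqref{eq: recursion}. All the quantities involved are nonnegative, so summing over $\Omega$ shows that $v(\varphi(Q))$ and $m(sw)v(Q)$ are either equal or both at least $2v(z)$.

\smallskip
\noindent\textbf{Step 2.}
By the multiplicativity of Gauss norms and Step~1, for every $\theta>0$,
\begin{equation}\label{eq: Jensen}
\begin{aligned}
\sum_\zeta\min\{v(\zeta),\theta\}&=\min\{200\theta,\ 20\theta+v(\varphi(Q)),\ v(z)\}\\
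&=\min\{200\theta,\ 20\theta+m(sw)v(Q),\ v(z)\}.
\end{aligned}
\end{equation}
The numbers $v(\zeta)$ are the break points of this function of $\theta$. Hence $v(\zeta)\leq v(z)/20$, and $v(\zeta)$ is one of
$$ \frac{v(z)}{200},\qquad \frac{m(sw)v(Q)}{180},\qquad \frac{v(z)-m(sw)v(Q)}{20}. $$
In particular, $v(\zeta)/v(Q)\in\mathbb{Z}_{(7)}$, and so $7v(\zeta)\neq v(Q)$. Thus no cancellation occurs in $Q'$: this point is balanced, and
$$ v(Q')=\min\{v(Q),7v(\zeta)\}. $$
This proves (a) for $Z'$. If $v(Q')=7v(\zeta)$, then both sides of (b) for $Z'$ and $sw$ equal $7v(\zeta)$. If $v(Q')=v(Q)$, then (b) follows from \eqref{eq: truncated} and \eqref{eq: Lipschitz}, because $v(Q'-Q)=7v(\zeta)\leq2v(z)$. Hence $Z'$ is adapted to $sw$.

\smallskip
\noindent\textbf{Step 3.}
For $\tau\geq1$, we have $h_{Z'}(\tau)=\min\{7v(\zeta),\tau v(Q)\}$. Applying \eqref{eq: Jensen} with $\theta=\tau v(Q)/7$, we obtain
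$$ \sum_\zeta h_{Z'}(\tau)=h_Z\left(\frac{\min\{200\tau,\ 20\tau+7m(sw)\}}{q_s}\right). $$
There are $q_s$ points $Q$ of type $s$, so \eqref{eq: one step} holds for $\tau\geq1$. Both sides are linear on $[0,1]$, and the claim follows.

For a general $\xi\in\C^3$, the point $t\xi$ is adapted to the empty word, since $\mu_\omega(0)\in\{1,2,3\}$ for all $\omega$. Moreover, $h_{t\xi}=h_0$. By induction, every $Z\in f_\Omega^{-n}(t\xi)$ is adapted to a word of length $n$, and $\sum_Zh_Z=\sum_{|w|=n}S_wh_0$. We conclude by \eqref{eq: hZ and v} and Lemma~\ref{lem: fibre formula}.
\end{proof}

\subsection{Digits and the first return operator}

Put $L:=200$ and $M:=2^L$. A \emph{digit sequence} is a sequence $\bn=(n_k)_{k>L}$ of integers with $0\leq n_k\leq M$. Let $\one_k$ be the sequence with entry $1$ in position $k$ and zeros elsewhere.

Enumerate the words in $\{1,2\}^L$ once and for all. To $\bn$ we associate the set $\Omega=\{\omega^1,\ldots,\omega^M\}$, where $\omega^i_0=0$, the word $\omega^i_1\cdots\omega^i_L$ is the $i$-th word of the list, and
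$$
\omega^i_k:=
\begin{cases}
3, & \text{if }i\leq n_k,\\
1, & \text{if }i>n_k
\end{cases}
\qquad(k>L).
$$
We write $f_\bn:=f_\Omega$.

Each $\omega^i$ contains the letter $0$ in its initial position and nowhere else. By \eqref{eq: recursion}, this has two consequences. First, $m(sw)=M$ whenever $s\neq0$. Second, if $u$ is a word in $\{1,\ldots,5\}$, possibly empty, then $m(0u0w)=m(0u)$ for every $w$. We therefore cut words at the occurrences of $0$. Put $S:=S_{1400,M}$ and $I:=[\frac1{1400},\frac1{1001}]$. For $\beta\in I$, define
$$ T_{\beta,\bn}:=\sum_u\beta^{|u|+1}S_{7,m(0u)}\,S^{|u|}, $$
where $u$ runs over all finite words in $\{1,\ldots,5\}$. The series converges in norm, and $\|T_{\beta,\bn}\|\leq200\beta/(1-1000\beta)$. The operator $T_{\beta,\bn}$ is positive and preserves $\cC$. We denote its spectral radius by $\rho(\beta,\bn)$.

Since $20+7M\geq200$, we have
\begin{equation}\label{eq: S at one}
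(Sh)(1)=1400\,h(1/7)=200\,h(1)\qquad(h\in\cB).
\end{equation}
Every word in $\Sigma$ is uniquely a word in $\{1,\ldots,5\}$ followed by finitely many blocks $0u$. Hence, as an equality in $[0,+\infty]$,
\begin{equation}\label{eq: generating series}
\sum_{n\geq0}a_n\beta^n=\frac1{1-1000\beta}\sum_{j\geq0}(T_{\beta,\bn}^jh_0)(1).
\end{equation}

We will repeatedly use the following consequence of positivity. Let $T=T_{\beta,\bn}$, $\psi\in\cB$, $N\geq1$, and $r>0$. Then
\begin{equation}\label{eq: subsolution}
T^N\psi\geq r\psi\ \text{ and }\ \psi(1)>0\quad\Longrightarrow\quad\rho(\beta,\bn)^N\geq r,
\end{equation}
because $(T^{Nj}\psi)(1)\geq r^j\psi(1)$ for all $j$.

Part (1) of the next lemma is an inequality of Doeblin--Fortet type \cite{DF37}. Part (2) uses the fixed point method of Krein and Rutman \cite{KR48}.

\begin{lemma}\label{lem: spectral}
Let $\beta\in I$, and write $T=T_{\beta,\bn}$ and $\rho=\rho(\beta,\bn)$.
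\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item For each $j\geq1$, there is $C_j>0$ such that $T^j\iota\leq(23\beta)^j\iota+C_jh_0$.
\item There is $h\in\cC$ with $h(1)=1$ and $Th=\rho h$. Moreover,
$$ 24\beta\leq\frac{7\beta}{1-1000\beta}\leq\rho\leq\frac{200\beta}{1-1000\beta}\leq200. $$
\item The function $\rho(\cdot,\bn)$ is strictly increasing on $I$ and continuous on its interior.
\item If $\rho=1$, then $\lambda_2(f_\bn)=1/\beta$.
\item If $\bn$ and $\bn'$ agree up to position $k>L$, then
$$ \rho(\beta,\bn')\leq(1+10M5^{-k})\rho(\beta,\bn). $$
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in\cC$, the limit of $h(\tau)/\tau$ as $\tau\to\infty$ exists, and each $S_{q,m}$ multiplies it by $20$. Hence $T$ multiplies it by $20\beta/(1-100\beta)<23\beta$. Thus $T^j\iota\leq(23\beta)^j\iota$ outside a bounded interval. On that interval, $T^j\iota$ is bounded by a multiple of $h_0$. This proves (1).

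For $h\in\cC$, we have $(S_{7,m}h)(1)\geq7h(1)$. By \eqref{eq: S at one},
$$ (Th)(1)\geq\frac{7\beta}{1-1000\beta}h(1)\geq24\beta\,h(1). $$
The convex set $\{h\in\cC:h(1)=1\}$ consists of $1$-Lipschitz functions satisfying $h_0/7\leq h\leq\iota$. It is compact for locally uniform convergence, and $h\mapsto Th/(Th)(1)$ is a continuous self-map of it. The Schauder--Tychonoff theorem gives an element $h$ of this set with $Th=rh$, where $r=(Th)(1)\geq24\beta$. Clearly $r\leq\rho$. By (1), we have $T\iota\leq23\beta\iota+7C_1h$. Iterating this and using $23\beta<r$, we get $T^j\iota\leq Cr^j\iota$ with $C$ independent of $j$. Positivity gives $\|T^j\|=\|T^j\iota\|$, so $\rho\leq r$. Together with the bound for $\|T\|$, this proves (2).

If $\beta'<\beta$ in $I$, then $(\beta'/\beta)T_{\beta,\bn}-T_{\beta',\bn}$ is positive, so $\rho(\beta',\bn)\leq(\beta'/\beta)\rho(\beta,\bn)$. Moreover, $\|T^j\|=(T^j\iota)(1)$ is a power series in $\beta$ with nonnegative coefficients. Its logarithm is therefore convex in $\log\beta$, and the same holds for $\log\rho$. This proves (3).

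Suppose that $\rho=1$. By (2), $\beta$ lies in the interior of $I$. By (3), the series \eqref{eq: generating series} converges at every smaller parameter in $I$. On the other hand, (1) and (2) give
$$ 1=(T^jh)(1)\leq(T^j\iota)(1)\leq(23\beta)^j+C_1\sum_{i=0}^{j-1}(23\beta)^{j-1-i}(T^ih_0)(1). $$
Since $23\beta<1$, summing over $j$ shows that \eqref{eq: generating series} diverges at $\beta$. Its radius of convergence is therefore $\beta$, and (4) follows from Proposition~\ref{prop: transfer}.

In (5), the numbers $m(0u)$ for $\bn$ and $\bn'$ coincide unless $u$ begins with one of the $M$ words $\omega^i_1\cdots\omega^i_k$. Such words form a proportion at most $M5^{-k}$ of the words of any given length. By concavity, $S_{7,m'}\psi\leq10S_{7,m}\psi$ for all $\psi\in\cC$ and $m,m'>0$. Hence $T_{\beta,\bn'}\psi\leq(1+10M5^{-k})T\psi$ for $\psi\in\cC$. Take for $\psi$ the eigenfunction of $T_{\beta,\bn'}$ given by (2), and apply \eqref{eq: subsolution}.
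\end{proof}

\subsection{Comparison of consecutive digits}

Throughout this subsection, $\beta\in I$ is fixed. For $k\geq1$, put $\Lambda_k:=7\cdot1400^{k-1}$. We first show that $T_{\beta,\bn}$ is an affine function of each digit.

\begin{lemma}\label{lem: affine}
For each $k>L$, there is a number $\gamma_k\in[\Lambda_k/2,2\Lambda_k]$, independent of $\bn$, with the following property. Put
$$
\begin{aligned}
D_k&:=2S_{7,\gamma_k+280\Lambda_k}-S_{7,\gamma_k}-S_{7,\gamma_k+560\Lambda_k},\\
E_k&:=\beta D_k\sum_{j\geq k}5^{j-k}(\beta S)^j.
\end{aligned}
$$
Then $T_{\beta,\bn+\one_k}=T_{\beta,\bn}+E_k$ whenever $n_k<M$.
\end{lemma}

\begin{proof}
Let $u=u_1\cdots u_j$ be a word in $\{1,\ldots,5\}$, and fix $i$. Let $k$ be the first position with $u_k\neq\omega^i_k$, and put $\kappa:=\kappa(u_k,\omega^i_k)$. If there is no such position, put $k:=j+1$ and $\kappa:=1$. By \eqref{eq: recursion},
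$$ m_{\omega^i}(0u)=\pi_k+(\kappa-1)\Lambda_k,\qquad \pi_k:=\Lambda_k-5-565(\Lambda_1+\cdots+\Lambda_{k-1}). $$
Here $\pi_1=2$, and $\Lambda_k/2\leq\pi_k\leq\Lambda_k$ for $k\geq2$.

If $u$ does not begin with a word of $\{1,2\}^L$, then $m(0u)$ is independent of $\bn$. Otherwise, there is a unique $i$ for which $k>L$. For $1\leq l\leq L$, exactly $2^{L-l}$ of the other sequences first differ from $u$ in position $l$, and each of them has $\kappa=561$. Thus, with $k$ and $\kappa$ attached to this $i$,
$$ m(0u)=\gamma_k+(\kappa-1)\Lambda_k,\qquad \gamma_k:=\pi_k+\sum_{l=1}^L2^{L-l}(\pi_l+560\Lambda_l). $$
The last sum lies between $0$ and $562\Lambda_L\leq\Lambda_k$, which gives the bounds on $\gamma_k$.

Now fix the length $j\geq L$ and the index $i$. The word $\omega^i_1\cdots\omega^i_j$ gives the value $\gamma_{j+1}$. For $L<k\leq j$, the four letters $u_k\neq\omega^i_k$ give the values
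$$
\begin{array}{ll}
\gamma_k,\ \gamma_k,\ \gamma_k,\ \gamma_k+560\Lambda_k, & \text{if }\omega^i_k=1,\\[2pt]
\gamma_k,\ \gamma_k,\ \gamma_k+280\Lambda_k,\ \gamma_k+280\Lambda_k, & \text{if }\omega^i_k=3,
\end{array}
$$
each for $5^{j-k}$ words $u$. These lists do not depend on the other letters of $\omega^i$. Increasing $n_k$ by one changes a single letter $\omega^i_k$ from $1$ to $3$. It therefore adds $5^{j-k}D_k$ to $\sum_{|u|=j}S_{7,m(0u)}$ if $j\geq k$, and nothing if $j<k$.
\end{proof}

Write $\hat\tau:=180\tau/7$, and for $k>L$ put
$$ W_k:=\{\tau:2\gamma_k\leq\hat\tau\leq140\gamma_k\}\subset[1,\infty). $$

\begin{lemma}\label{lem: size of digits}
Let $0\neq h\in\cC$ and $k>L$. Then $E_kh\geq0$, and $(E_kh)(\tau)=0$ if $\hat\tau\leq\gamma_k$. Moreover,
$$ \inf_{W_k}E_kh>0,\qquad \sup_{[0,\infty)}E_kh\leq70^8\inf_{W_{k+1}}E_{k+1}h. $$
\end{lemma}

\begin{proof}
Let $\psi\in\cC$, and denote its right derivative by $\psi'$. For $\tau\geq1$,
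$$ (S_{7,m}\psi)(\tau)=7\psi\bigl(\tfrac{20}7\tau+\min\{m,\hat\tau\}\bigr). $$
As a function of $m$, this is concave, nondecreasing, and constant for $m\geq\hat\tau$. Hence $D_k\psi\geq0$, with equality when $\hat\tau\leq\gamma_k$; this includes $\tau=1$ and, by linearity, all $\tau\leq1$. We also obtain
\begin{equation}\label{eq: upper D}
D_k\psi\leq(S_{7,\gamma_k+280\Lambda_k}-S_{7,\gamma_k})\psi\leq7\cdot280\Lambda_k\,\psi'(\gamma_k).
\end{equation}
If $\tau\in W_k$, then $\hat\tau\leq280\Lambda_k$ and $\frac{200}7\tau\leq160\gamma_k$. Therefore
\begin{equation}\label{eq: lower D}
(D_k\psi)(\tau)=7\psi\bigl(\tfrac{200}7\tau\bigr)-7\psi\bigl(\tfrac{20}7\tau+\gamma_k\bigr)\geq7\gamma_k\,\psi'(160\gamma_k).
\end{equation}
Finally, the chain rule and concavity give
\begin{equation}\label{eq: derivative}
(S\psi)'(\tau)\geq20\,\psi'(\tau/7)\qquad(\tau\geq1).
\end{equation}

Put $\psi_k:=\sum_{j\geq k}5^{j-k}(\beta S)^jh\in\cC$, so that $E_kh=\beta D_k\psi_k$. By \eqref{eq: S at one}, we have $\psi_k'>0$ on $[0,1)$. Since $\psi_k-5\beta S\psi_k\in\cC$, inequality \eqref{eq: derivative} gives $\psi_k'(\tau)\geq100\beta\,\psi_k'(\tau/7)$ for $\tau\geq1$. Hence $\psi_k'>0$ everywhere, and \eqref{eq: lower D} shows that $\inf_{W_k}E_kh>0$.

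Comparing coefficients, we see that $\psi_{k+1}-(\beta S)^8\psi_k\in\cC$. Moreover, $\gamma_{k+1}\leq5600\gamma_k$, so $160\gamma_{k+1}\leq7^8\gamma_k$. Applying \eqref{eq: derivative} eight times and using $20\beta\geq1/70$, we get
$$ \psi_{k+1}'(160\gamma_{k+1})\geq\psi_{k+1}'(7^8\gamma_k)\geq70^{-8}\psi_k'(\gamma_k). $$
Since $\gamma_{k+1}\geq280\Lambda_k$, the last assertion follows from \eqref{eq: upper D} for $\psi_k$ and \eqref{eq: lower D} for $\psi_{k+1}$.
\end{proof}

The words $u=33\cdots3$, including the empty word, satisfy $m(0u)=2M$. Their contribution to $T_{\beta,\bn}$ is
$$ A:=\sum_{j\geq0}\beta^{j+1}S_{7,2M}\,S^j. $$
Thus $A$ does not depend on $\bn$, and both $A$ and $T_{\beta,\bn}-A$ are positive.

\begin{lemma}\label{lem: window}
Let $0\leq\chi\in\cB$, $k>L$, and $J\geq1$. If $\tau\geq1$ and $(20/7)^J\hat\tau\geq2\gamma_k$, then
$$ (A^J\chi)(\tau)\geq200^{-J}\inf_{W_k}\chi. $$
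\end{lemma}

\begin{proof}
For every $j\geq0$, we have $A^J\chi\geq(\beta S_{7,2M})^J(\beta S)^j\chi$. The value of the right-hand side at $\tau$ is
$$ (7\beta)^J(1400\beta)^j\chi(\tau_j), $$
provided that $\tau_0,\ldots,\tau_{j-1}\geq1$. Here $\tau_0\geq(20/7)^J\tau$ is independent of $j$, and
$$ \tau_{i+1}:=\frac{\min\{200\tau_i,\ 20\tau_i+7M\}}{1400}\in\left[\frac{\tau_i}{70},\frac{\tau_i}{7}\right]. $$
Let $j$ be the first index with $\hat\tau_j\leq140\gamma_k$. Then $\hat\tau_j\geq2\gamma_k$, so $\tau_j\in W_k$ and all the earlier terms are at least $1$. The result follows from $1400\beta\geq1$.
\end{proof}

We can now prove the key comparison.

\begin{proposition}\label{prop: comparison}
Let $\bn$ be a digit sequence, and let $k>L$ satisfy $n_k<M$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item We have $\rho(\beta,\bn)<\rho(\beta,\bn+\one_k)$.
\item If $n_{k+1}=0$, then $\rho(\beta,\bn+\one_k)\leq\rho(\beta,\bn+M\one_{k+1})$.
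\end{enumerate}
\end{proposition}

\begin{proof}
For (1), put $\rho:=\rho(\beta,\bn)$ and $T':=T_{\beta,\bn+\one_k}$. Let $h$ be the eigenfunction of $T_{\beta,\bn}$ from Lemma~\ref{lem: spectral}(2), and put $\chi:=E_kh\geq0$. By Lemma~\ref{lem: affine}, we have $T'h=\rho h+\chi$. By Lemmas~\ref{lem: size of digits} and~\ref{lem: window}, for a sufficiently large $J$ the function $A^J\chi$ is bounded below on $[1,\infty)$ by a positive constant. Hence $A^J\chi\geq\varepsilon h_0$ for some $\varepsilon>0$. With $N:=J+1$, we obtain
$$ (T')^Nh=\rho^Nh+\sum_{j=0}^J\rho^{J-j}(T')^j\chi\geq\rho^Nh+\varepsilon h_0. $$
Let $C_N$ be the constant of Lemma~\ref{lem: spectral}(1) for $T'$. Choose $0<\delta<1$ with $\delta C_N\leq\varepsilon$, and put $\psi:=h-\delta\iota$. The number $\delta':=\delta(\rho^N-(23\beta)^N)$ is positive because $\rho\geq24\beta$. Since $\iota\geq\psi$,
$$ (T')^N\psi\geq\rho^Nh-\delta(23\beta)^N\iota=\rho^N\psi+\delta'\iota\geq(\rho^N+\delta')\psi. $$
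As $\psi(1)>0$, assertion (1) follows from \eqref{eq: subsolution}.

For (2), put $\rho:=\rho(\beta,\bn+\one_k)$ and $T':=T_{\beta,\bn+M\one_{k+1}}$. Let $h$ be the eigenfunction of $T_{\beta,\bn+\one_k}$, and put $\chi:=E_{k+1}h\geq0$. By Lemma~\ref{lem: affine},
$$ T'h=\rho h-E_kh+M\chi. $$
If $(E_kh)(\tau)\neq0$, then $\hat\tau>\gamma_k$, and in particular $\tau\geq1$. Since $(20/7)^9>11200\geq2\gamma_{k+1}/\gamma_k$, Lemma~\ref{lem: window} applies to $W_{k+1}$ with $J=9$. Combining it with Lemma~\ref{lem: size of digits}, we obtain $E_kh\leq70^8\,200^9A^9\chi$ on $[0,\infty)$. Now $\rho\leq200$ and $70^8\,200^{18}<2^{200}=M$. Hence
\begin{equation}\label{eq: carry}
E_kh\leq M(A/\rho)^9\chi.
\end{equation}
Put $\tilde\chi:=(M/\rho)\sum_{j=0}^8(A/\rho)^j\chi\geq0$. Then $M\chi+A\tilde\chi=\rho\tilde\chi+M(A/\rho)^9\chi$. Since $T'-A$ is positive, \eqref{eq: carry} gives
$$ T'(h+\tilde\chi)\geq\rho h-E_kh+M\chi+A\tilde\chi\geq\rho(h+\tilde\chi). $$
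Another application of \eqref{eq: subsolution} proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}

We choose the digits greedily, as in R\'enyi's expansions of real numbers \cite{Ren57}.

\begin{proof}
\noindent\textbf{Step 1.}
Let $\mathbf{0}$ be the zero sequence. By Lemma~\ref{lem: spectral}(2) and (3), there is $\beta_0\in[\frac1{1200},\frac1{1007}]$ with $\rho(\beta_0,\mathbf{0})=1$. Proposition~\ref{prop: comparison}(1) gives $\rho(\beta_0,M\one_{L+1})>1$. By Lemma~\ref{lem: spectral}(3), there is $\beta_1<\beta_0$ in $I$ such that
$$ \rho(\beta,\mathbf{0})\leq1<\rho(\beta,M\one_{L+1})\qquad\text{for every }\beta\in[\beta_1,\beta_0]. $$

\smallskip
\noindent\textbf{Step 2.}
Fix $\beta\in[\beta_1,\beta_0]$. For $k\geq L$, we construct digit sequences $\bn^{(k)}$, vanishing after position $k$, such that
\begin{equation}\label{eq: greedy}
\rho(\beta,\bn^{(k)})\leq1<\rho(\beta,\bn^{(k)}+M\one_{k+1}).
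\end{equation}
By Step~1, we can start with $\bn^{(L)}:=\mathbf{0}$. Given $\bn^{(k)}$, let $j\in\{0,\ldots,M\}$ be the largest integer with $\rho(\beta,\bn^{(k)}+j\one_{k+1})\leq1$, and set $\bn^{(k+1)}:=\bn^{(k)}+j\one_{k+1}$. By \eqref{eq: greedy}, we have $j<M$. The maximality of $j$ and Proposition~\ref{prop: comparison}(2) give
$$ 1<\rho(\beta,\bn^{(k+1)}+\one_{k+1})\leq\rho(\beta,\bn^{(k+1)}+M\one_{k+2}). $$
This is \eqref{eq: greedy} for $k+1$.

Let $\bn$ be the digit sequence which agrees with every $\bn^{(k)}$ up to position $k$. By Lemma~\ref{lem: spectral}(5), both spectral radii in \eqref{eq: greedy} tend to $\rho(\beta,\bn)$. Thus $\rho(\beta,\bn)=1$, and $\lambda_2(f_\bn)=1/\beta$ by Lemma~\ref{lem: spectral}(4).

\smallskip
\noindent\textbf{Step 3.}
We have realized every number in $[\beta_0^{-1},\beta_1^{-1}]$. Since $\lambda_2(f^s)=\lambda_2(f)^s$, the iterates of these germs realize every number in $[\beta_0^{-s},\beta_1^{-s}]$ for every $s\geq1$. All of them have zero differential at the origin. As $\beta_1<\beta_0<1$, we have $\beta_1^{-s}\geq\beta_0^{-s-1}$ for all large $s$. Consecutive intervals then overlap, and their union contains a half-line $[\lambda_*,+\infty)$.
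\end{proof}

\section{Higher dimensions}

\begin{lemma}\label{lem: extra variable}
Let $f$ be a finite germ of $(\C^d,0)$, let $1\leq k\leq d-1$, and let $w$ be an additional coordinate.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item The germ $F(x,w):=(f(x),w)$ satisfies $e_{k+1}(F)=e_k(f)$.
\item If $\fm^N\subseteq f^*\fm$, then the germ $F(x,w):=(f(x),w^N)$ satisfies $e_k(F)=e_k(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the span of $k+1$ general combinations of the components of $F$ has a basis $w-l_0\circ f,\ l_1\circ f,\ldots,l_k\circ f$, where the $l_i$ are general linear forms. Use the first element to eliminate $w$. The $d-k$ general linear forms in $(x,w)$ become general combinations of $x_1,\ldots,x_d,l_0\circ f$, which generate $\fm$. By Teissier's theorem, the resulting colength is $e_k(f)$.

In (2), the span of $d+1-k$ general linear forms in $(x,w)$ has a basis consisting of $w-l_0(x)$ and $d-k$ general linear forms in $x$. After eliminating $w$, the $k$ general combinations of the components of $F$ become general combinations of $l_0^N$ and the components of $f$. These elements generate $f^*\fm$, and Teissier's theorem applies again.
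\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: all dimensions}]
If $\fm^N\subseteq f^*\fm$, then $\fm^{N^n}\subseteq(f^n)^*\fm$ for all $n$. Thus both parts of Lemma~\ref{lem: extra variable} apply to all iterates, and they give the corresponding equalities of local dynamical degrees. Start with a germ of $(\C^3,0)$ with $\lambda_2=\lambda$, given by Theorem~\ref{thm: main}. Apply the first construction $k-2$ times and the second $d-1-k$ times.
\end{proof}

\section{Further questions}

\subsection{Small degrees}

Theorem~\ref{thm: main} and Remark~\ref{rem: restrictions} determine the set of second local dynamical degrees in dimension three outside the bounded interval $[2^{1/3},\lambda_*)$.

\begin{question}
What is the infimum of the admissible constants $\lambda_*$? What is the largest $\lambda$ such that only countably many second local dynamical degrees of finite germs of $(\C^3,0)$ are smaller than $\lambda$?
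\end{question}

\subsection{Polynomial germs}

The six exponentials theorem does not tell us which of the three numbers in Theorem~\ref{thm: polynomial}(2) is transcendental.

\begin{question}
Are all three of them transcendental? More generally, which real numbers belong to the countable set of local dynamical degrees of finite polynomial germs?
\end{question}

\end{document}
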